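\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\re}{\operatorname{Re}}

\title[Quadratic Schr\"odinger equations in $\R^3$]
{On the small data problem for quadratic Schr\"odinger equations in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider $i\partial_tu+\Delta u=\lambda_1u^2+\lambda_2\bar u^2+\lambda_3|u|^2$ in $\R^3$. For $\lambda_3=0$ we prove global well-posedness and scattering for small data in the critical space $\dot H^{-1/2}$, with no weight or symmetry, and local well-posedness in $H^{-1/2}$. The scattering result fails for every $\lambda_3\ne0$. For the nonlinearity $|u|^2$ we prove that small data blow up: if $0\neq\phi\in L^2\cap\dot H^{-1/2}$, the solution with datum $\varepsilon\phi$ lives at most for a time $\exp(C\varepsilon^{-2})$.
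\end{abstract}
\maketitle

\section{Introduction}
This paper deals with the Cauchy problem
\begin{equation}\label{NLS}
\left\{\begin{array}{l}
i\partial_tu+\Delta u=\lambda_1u^2+\lambda_2\bar u^2+\lambda_3|u|^2,\\
u(0,x)=\phi(x),
\end{array}\right.
\end{equation}
where $u$ is a complex-valued function on $\R^+\times\R^3$ and $\lambda_j\in\mathbb C$. Such terms appear in the optics of quadratic media, and when a nonlinear Schr\"odinger equation is expanded around a nonzero constant state. The scaling $u_\rho(t,x)=\rho^2u(\rho^2t,\rho x)$ preserves the equation and the $\dot H^{-1/2}$ norm. In $\R^3$ the power $2$ is the Strauss exponent \cite{St}, at which the decay of free waves just fails to give global solutions.

For $\lambda_3=0$, Tao \cite{Tao} proved local well-posedness in $H^s$ for $s>-1/2$, and norm inflation occurs for $s<-1/2$ \cite{Ki}. Hayashi and Naumkin \cite{HN} and Germain, Masmoudi and Shatah \cite{GMS} proved scattering for small data in weighted spaces. Critical spaces were reached for related equations without resonances, see for instance \cite{IKO}. The term $u^2$ is resonant whenever the two incoming frequencies are orthogonal. As far as we know, both the endpoint $s=-1/2$ and scattering in unweighted Sobolev spaces were open for it.

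For the term $|u|^2$, Ginibre and Hayashi \cite{GH} obtained almost global existence. Wang \cite{Wa} obtained global solutions when the nonlinearity has an extra gain at low frequency. Blow-up for $|u|^p$ is known when $p\le5/3$ \cite{IW}, and for $p=2$ when the data decay too slowly to lie in $\dot H^{-1/2}$ \cite{II}. Miyazaki and Sobajima \cite{MS} ruled out scattering states below the Strauss exponent. To our knowledge, it was not known whether small Schwartz data give global solutions for $|u|^2$.

We answer these questions. The main ingredient of the well-posedness results is an idea used by Darwich \cite{Da} for the KP-Burgers I equation. In a Besov version of Bourgain's spaces, he takes the trilinear estimate of Ionescu, Kenig and Tataru \cite{IKT}, which comes from transversality and is efficient in the frequencies but has no room in the modulations. He interpolates it with a Strichartz estimate, which has such room, and the dissipation then allows him to sum.

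Here there is no dissipation, and the difficulty lies at small modulations, that is, at large times. Transversality estimates of Loomis--Whitney type \cite{BCW,BH} then lose a logarithm of the time. We observe that transversality uses only two space directions. The curvature in the third one makes waves created at distant times almost orthogonal (Lemma \ref{key}). With this decay, the interpolation with Strichartz estimates can be done globally in time, in the spaces of bounded quadratic variation of \cite{HHK}. For bilinear restriction estimates, a transfer to these spaces was carried out by Candy and Herr \cite{CH}.

The blow-up result has a different proof, by the test function method of \cite{IW,II}. As in \cite{MS}, we compare an upper bound for the local mass with the mass carried by the radiation. At the critical exponent the two have the same order, and we gain a logarithm from a positive solution of the adjoint equation. This follows the strategy of Yordanov and Zhang \cite{YZ} for the critical wave equation.

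Section \ref{sec2} contains the notation and the statements. Section \ref{sec3} gives the linear estimates, and Section \ref{sec4} the Strichartz and bilinear estimates. Well-posedness and scattering are proved in Section \ref{sec5}, and the negative results in Section \ref{sec6}.

\section{Notations and main results}\label{sec2}
We write $a\lesssim b$ if $a\le Cb$, and $a\sim b$ if $a\lesssim b\lesssim a$. The letters $K,N$ denote numbers in $2^{\mathbb Z}$, and $P_N$ is the Fourier projection on $\{N\le|\xi|<2N\}$. We set $U(t)=e^{it\Delta}$ and
\[
\I F(t)=-i\int_0^tU(t-t')F(t')\,dt',\qquad \B(u,v)=\I(\lambda_1uv+\lambda_2\bar u\bar v).
\]
For $0<T\le\infty$, let $V=V_T$ be the Banach space of continuous maps $u:[0,T)\to L^2$ for which
\[
\|u\|_V^2=\|u(0)\|_{L^2}^2+\sup_{t_0<\dots<t_n}\sum_j\|U(-t_{j+1})u(t_{j+1})-U(-t_j)u(t_j)\|_{L^2}^2
\]
is finite. We work in the Besov-type spaces defined by
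\[
\|u\|_{X^s}^2=\sum_NN^{2s}\|P_Nu\|_{V_\infty}^2,\qquad
\|u\|_{Y_T}^2=\|P_{<1}u\|_{V_T}^2+\sum_{N\ge1}N^{-1}\|P_Nu\|_{V_T}^2.
\]
Their elements are continuous with values in $\dot H^s$ and $H^{-1/2}$ respectively. When $\lambda_3=0$, a solution is a fixed point of
\begin{equation}\label{Duh}
u=U(t)\phi+\B(u,u).
\end{equation}
For rough $u$, we define $\B(u,u)$ as the sum of its dyadic pieces, which converges by Section \ref{sec5}. If $u\in C_tL^2$, this is the usual Duhamel term.

\begin{theorem}\label{Th1}
Let $\lambda_3=0$.

\emph{(a)} There is $\delta>0$ such that, if $\|\phi\|_{\dot H^{-1/2}}<\delta$, then \eqref{NLS} has a unique solution $u\in X^{-1/2}$. The map $\phi\mapsto u$ is real-analytic, and there is $\phi_+\in\dot H^{-1/2}$ with
\[
\lim_{t\to\infty}\|u(t)-U(t)\phi_+\|_{\dot H^{-1/2}}=0,\qquad
\|\phi_+-\phi\|_{\dot H^{-1/2}}\lesssim\|\phi\|_{\dot H^{-1/2}}^2.
\]
If also $\phi\in\dot H^s$ for some $s>-1/2$, and $\delta$ is small depending on $s$, then $u\in X^s$ and the convergence holds in $\dot H^s$.

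\emph{(b)} For every $\phi\in H^{-1/2}$ there are $T>0$ and a unique solution in $Y_T$. It depends analytically on the datum in a neighbourhood of $\phi$.
\end{theorem}

For $\phi\in L^2$ and any $\lambda_j$, a contraction in $L^4_tL^3_x$ gives a solution in $C_tL^2$, bounded by $2\|\phi\|_{L^2}$ on a time interval of length $c\|\phi\|_{L^2}^{-4}$ (see \cite{Ts}). We denote its maximal time by $T(\phi)$. If $T(\phi)<\infty$, then $\|u(t)\|_{L^2}\to\infty$ as $t\to T(\phi)$.

\begin{theorem}\label{Th2}
Let $\lambda_3\ne0$.

\emph{(a)} There is an absolute constant $c_0>0$ with the following property. Suppose that $|\lambda_1|+|\lambda_2|\le c_0|\lambda_3|$ and $0\ne\phi\in L^2\cap\dot H^{-1/2}$. Then there is $C=C(\phi,\lambda_3)$ such that, for all small $\varepsilon>0$,
\[
T(\varepsilon\phi)\le\exp(C\varepsilon^{-2}).
\]

\emph{(b)} For arbitrary $\lambda_1,\lambda_2$, no solution $u\in X^{-1/2}\cap C(\R^+;L^2)$ has a nonzero scattering state $\phi_+$.
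\end{theorem}

\begin{rem}
Part (a) of Theorem \ref{Th2} applies to every nonzero Schwartz function, with no sign condition. Part (b) shows that the conclusion of Theorem \ref{Th1}(a) for data in $L^2\cap\dot H^{-1/2}$ holds only if $\lambda_3=0$. We do not prove blow-up when $|\lambda_1|+|\lambda_2|>c_0|\lambda_3|$, and we prove no lower bound for the lifespan.
\end{rem}

Theorem \ref{Th1} is obtained in two steps.

\noindent\textbf{Step 1.} We reduce the estimate of $\B$ to a trilinear estimate for functions that are piecewise free waves.

\noindent\textbf{Step 2.} For these we prove two bounds. The first has the right dependence on the frequencies, up to a logarithm. The second loses a power of the frequency ratio, but gains when the pieces are small. We then interpolate.

\section{Linear estimates}\label{sec3}
\subsection{The free term and step waves}
Clearly $\|U(t)\phi\|_{X^s}\sim\|\phi\|_{\dot H^s}$. A \emph{step wave} is a function
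\[
u=\sum_J1_J(t)U(t)f_J,
\]
where the $J$ are finitely many disjoint bounded intervals and $f_J\in L^2$. For such a representation we set $[u]_2=(\sum_J\|f_J\|_{L^2}^2)^{1/2}$ and $[u]_\infty=\sup_J\|f_J\|_{L^2}$. The next lemma is a version of \cite[Proposition 2.5]{HHK}.

\begin{lemma}\label{atoms}
Let $\|u\|_{V_T}\le1$ and $T'<T$. On $[0,T')$ we have $u=\sum_{n\ge0}u^{(n)}$ in $L^\infty_tL^2_x$, where the $u^{(n)}$ are step waves with $[u^{(n)}]_2\lesssim1$ and $[u^{(n)}]_\infty\lesssim2^{-n}$. Their frequencies lie in the frequency support of $u$.
\end{lemma}
\begin{proof}
Let $f=U(-t)u$. Stop each time $f$ has moved by $2^{-n}$ since the previous stop, and let $f_n$ be constant between stops and equal to $f$ at the stops. There are at most $1+4^n$ steps, and $\|f-f_n\|_{L^\infty L^2}\le2^{-n}$. Take $u^{(0)}=U(t)f_0$ and $u^{(n)}=U(t)(f_n-f_{n-1})$.
\end{proof}

\subsection{The forcing term}
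By duality in $\ell^2L^2$, for $F\in L^1_{\rm loc}L^2$,
\begin{equation}\label{dual}
\|\I F\|_{V_T}=\sup\Big|\iint F\,\bar u_0\,dx\,dt\Big|,
\end{equation}
where $u_0$ runs over the step waves with $[u_0]_2\le1$ whose intervals have closure in $[0,T)$.

\subsection{Modulations}
Let $\phi=\sum1_J\phi_J$ be a step function with values in a Hilbert space. Then
\[
\int\|\phi(t+h)-\phi(t)\|^2dt\le4|h|\sum\|\phi_J\|^2.
\]
Averaging over $|h|\le1/L$ and using Plancherel's theorem, we get
\begin{equation}\label{step}
\int_{|\nu|\ge L}\|\hat\phi(\nu)\|^2d\nu\lesssim L^{-1}\sum_J\|\phi_J\|^2.
\end{equation}
Let $Q_L$ be a smooth projection on $\{|\tau+|\xi|^2|\le L\}$, with symbol $1$ on $\{|\tau+|\xi|^2|\le L/2\}$. It acts on $U(-t)u$ by convolution in time. So, for a step wave $u$, the function $Q_Lu$ is an average, with total mass $O(1)$, of step waves with the same $f_J$. By \eqref{step},
\begin{equation}\label{mod}
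\|(1-Q_L)u\|_{L^2_{t,x}}\lesssim L^{-1/2}[u]_2.
\end{equation}

\section{Strichartz and bilinear estimates}\label{sec4}
\begin{lemma}\label{Str}
Let $u,v$ be step waves with frequencies in two cubes of side at most $K$. Then, for the space-time norms,
\[
\|u\|_{L^{10/3}}\lesssim[u]_2^{3/5}[u]_\infty^{2/5},\quad
\|u\|_{L^4}\lesssim K^{1/4}[u]_2^{1/2}[u]_\infty^{1/2},\quad
\|u\|_{L^\infty}\lesssim K^{3/2}[u]_\infty.
\]
If the cubes are at distance $\gtrsim1$, then $\|uv\|_{L^2}\lesssim K[u]_2[v]_2$.
\end{lemma}
\begin{proof}
For free waves these are the Strichartz estimates in $L^{10/3}_{t,x}$ and $L^4_tL^3_x$, Bernstein's inequality, and Bourgain's bilinear estimate \cite{Bo}. Raise them to the power of the Lebesgue exponent and sum over the steps.
\end{proof}

We fix a small absolute constant $\kappa>0$. For $K\le1$ we put $B=4/K$. The following lemma handles the resonant interactions.

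\begin{lemma}\label{key}
Let $u_1,u_2$ be step waves with $[u_j]_2\le1$, whose frequencies lie in cubes of side $\kappa K$ centred at $p$ and $q$. Assume that
\[
|p|\sim1,\qquad|q|\sim K,\qquad|p\cdot q|\le\tfrac12|p||q|.
\]
Put $F=u_1u_2$. For every finite family of disjoint intervals $I$,
\begin{equation}\label{keyest}
\sum_I\Big\|\int_IU(-t)F(t)\,dt\Big\|_{L^2}^2\lesssim\min\big(\log^5B,\ B^C\|F\|_{L^2_{t,x}}^{1/8}\big).
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: decomposition of the time lag.}
Let $k(t,s)=\langle U(-t)F(t),U(-s)F(s)\rangle$. Take a smooth dyadic partition $1=\sum_{R\ge B}\psi_R(h)$. Here $\psi_B$ is supported in $|h|\le2B$, and for $R\ge2B$ we have $\psi_R=\psi(\cdot/R)$, with $\psi$ supported in $1/2\le|h|\le2$. The left side of \eqref{keyest} is at most $\sum_RS_R$, where
\[
S_R=\sum_I\Big|\int_I\int_I\psi_R(t-s)k(t,s)\,dt\,ds\Big|.
\]
By Young's inequality and Lemma \ref{Str},
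\begin{equation}\label{triv}
S_R\lesssim R\|F\|_{L^2}^2,\qquad\|F\|_{L^2}^2\lesssim K.
\end{equation}
In particular $S_B\lesssim1$. We claim that for $R\ge2B$,
\begin{equation}\label{SR}
S_R\lesssim(\log R)^4\min(1,B^CR^{-1/6}).
\end{equation}
Summing \eqref{SR} gives the first bound in \eqref{keyest}. The geometric mean of \eqref{triv} and \eqref{SR}, with weights $1/16$ and $15/16$, gives $S_R\lesssim B^CR^{-1/14}\|F\|_{L^2}^{1/8}$, and hence the second bound. It remains to prove \eqref{SR}.

\smallskip
\textbf{Step 2: regrouping the four waves.}
Let $f(t)$ and $g(t)$ be the Fourier transforms of $U(-t)u_1$ and $U(-t)u_2$. They take the values $f_J$ and $g_{J'}$ on their steps. In $k(t,s)$, call $\xi,\eta$ the frequencies at time $t$ and $\xi',\eta'$ those at time $s$, so that $\xi+\eta=\xi'+\eta'$. With $\zeta=\xi-\eta'=\xi'-\eta$ we obtain
\begin{equation}\label{cross}
k(t,s)=c\int e^{i(t\Omega-s\Omega')}\,\Psi(t,s;\zeta,\xi)\,\overline{\Psi(s,t;\zeta,\xi')}\,d\xi\,d\xi'\,d\zeta,
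\end{equation}
where
\[
\Psi(t,s;\zeta,\xi)=f(t,\xi)\overline{g(s,\xi-\zeta)},\qquad
\Omega=2\xi\cdot(\xi'-\zeta),\qquad\Omega'=2\xi'\cdot(\xi-\zeta).
\]
Note that $\Omega-\Omega'=2\zeta\cdot(\xi'-\xi)$.

Let $\chi_1,\chi_2$ be smooth cutoffs at scale $K$, equal to $1$ on the two cubes and supported in their doubles. We may insert $a(\xi)a(\xi')$ in \eqref{cross}, where $a(\xi)=\chi_1(\xi)\chi_2(\xi-\zeta)$. The hypotheses give $|p-q|\sim1$ and $|p\times q|\sim K$. Choose the first axis along $p-q$. On the support of $a$,
\begin{equation}\label{geom}
\zeta_1\sim1,\qquad\xi\times(\xi-\zeta)=p\times q+O(\kappa K).
\end{equation}

For $t_0\in\R$, define elements of $L^2_{\zeta,\xi}$ by
\[
\Phi_{JJ'}=(1+R^{-1}\partial_{\xi_1})^{-1}\big[e^{-2it_0\zeta\cdot\xi}f_J(\xi)\overline{g_{J'}(\xi-\zeta)}\big],
\qquad m(t_0)=\sum_{J,J'}\|\Phi_{JJ'}\|_{L^2}^2.
\]
Take the Fourier transform in $\xi$, with dual variable $z$. Then $\|\Phi_{JJ'}\|^2$ is the squared norm of $f_J(\xi)\overline{g_{J'}(\xi-\zeta)}$ with the weight $\langle(z_1-2t_0\zeta_1)/R\rangle^{-2}$. Since $\zeta_1\sim1$,
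\begin{equation}\label{mass}
\int m(t_0)\,\frac{dt_0}R\lesssim1.
\end{equation}

Let $\varphi\in C_c^\infty(-1,1)$ have integral $1$, and put $\chi(t,s)=\psi(t-s)\varphi(t)$. Then
\[
\psi_R(t-s)=\int\chi\Big(\frac{t-t_0}R,\frac{s-t_0}R\Big)\frac{dt_0}R.
\]
For fixed $t_0$, an interval $I$ contributes only if it meets $[t_0-3R,t_0+3R]$ in a length at least $R/2$. There are at most $12$ such intervals. Fix one, replace $(t,s)$ by $(t_0+Rt,t_0+Rs)$, and integrate by parts in $\xi_1$ and $\xi_1'$. Its contribution becomes a constant multiple of
\[
\Xi=\iint\langle A(t,s)\Phi(t,s),\Phi(s,t)\rangle\,dt\,ds,\qquad
\Phi(t,s)=\sum_{J,J'}1_{\tilde J}(t)1_{\tilde J'}(s)\Phi_{JJ'}.
\]
Here $\tilde J$ is the rescaled interval $J\cap I$, intersected with $[-3,3]$. For each $\zeta$, the operator $A(t,s)$ has the kernel
\[
R^2\chi(t,s)(1-R^{-1}\partial_{\xi_1})(1-R^{-1}\partial_{\xi'_1})\big[e^{iR(t\Omega-s\Omega')}a(\xi)a(\xi')\big]
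=R^2e^{iR(t\Omega-s\Omega')}\beta(t,s,\xi,\xi').
\]
Since $RK\ge1$, the amplitude $\beta$ and its $(t,s)$-derivatives are $O(1)$, and each $\xi$-derivative costs a factor $O(B)$. In particular $\|A(t,s)\|\lesssim R^2$. By \eqref{mass}, it suffices to show that
\begin{equation}\label{Xi}
|\Xi|\lesssim(\log R)^4\min(1,B^CR^{-1/6})\,m(t_0).
\end{equation}

\smallskip
\textbf{Step 3: transversality and curvature.}
Let $\hat A(\nu)=\iint e^{i(\nu_1t+\nu_2s)}A(t,s)\,dt\,ds$. We show that, uniformly in $\nu$ and $\zeta$,
\begin{equation}\label{Ahat}
\|\hat A(\nu)\|_{L^2\to L^2}\lesssim\min(1,B^CR^{-1/6}).
\end{equation}
The kernel $\K$ of $\hat A(\nu)$ satisfies
\[
|\K(\xi,\xi')|\lesssim R^2\langle R\Omega+\nu_1\rangle^{-2}\langle R\Omega'-\nu_2\rangle^{-2}.
\]
For fixed $\xi$, the functions $\Omega$ and $\Omega'$ are affine in $\xi'$, with gradients $2\xi$ and $2(\xi-\zeta)$. By \eqref{geom}, for every ball $D$ of radius $\sigma$,
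\begin{equation}\label{schur}
\int_D|\K(\xi,\xi')|\,d\xi'\lesssim\sigma/K.
\end{equation}
The same holds with $\xi$ and $\xi'$ exchanged. Taking $\sigma=K$, Schur's test gives the bound $1$ in \eqref{Ahat}. This is the Loomis--Whitney bound.

The second bound is an instance of the smoothing of Radon transforms with rotational curvature \cite[Chapter XI]{Stein}. We prove it directly, in order to control its dependence on $K$. Consider
\[
M(\xi',\xi'')=\int\K(\xi,\xi')\overline{\K(\xi,\xi'')}\,d\xi,\qquad h=\xi'-\xi''.
\]
By \eqref{schur}, the part $|h|\le R^{-1/3}$ of $M$ has Schur norm $\lesssim BR^{-1/3}$.

For $|h|>R^{-1/3}$, write $M$ as $R^4$ times an oscillatory integral in $(\xi,t,s,t',s')$. Its phase is $R\Theta$, where
\begin{align*}
\Theta={}&t\Omega(\xi,\xi')-s\Omega'(\xi,\xi')-t'\Omega(\xi,\xi'')+s'\Omega'(\xi,\xi'')\\
&+R^{-1}\big(\nu_1(t-t')+\nu_2(s-s')\big).
\end{align*}
We compute
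\begin{gather*}
(\partial_t+\partial_{t'})\Theta=2\xi\cdot h,\qquad(\partial_s+\partial_{s'})\Theta=-2(\xi-\zeta)\cdot h,\\
\nabla_\xi\Theta=2(t-t')(\xi'-\zeta)-2(s-s')\xi'+2(t'-s')h.
\end{gather*}
Let $n=\xi'\times(\xi'-\zeta)$. Then $n\cdot\nabla_\xi\Theta=2(t'-s')\,n\cdot h$, and $|t'-s'|\ge1/2$ on the support of the amplitude. So $|\nabla\Theta|$ controls the scalar products of $h$ with $\xi$, $\xi-\zeta$ and $n$. By \eqref{geom}, these three bounded vectors have determinant $\sim K^2$. Hence $|\nabla\Theta|\gtrsim K^2R^{-1/3}$.

The higher derivatives of $\Theta$ are bounded, so each integration by parts gains $B^CR^{-1/3}$. Fifteen of them give $|M|\lesssim B^CR^{-1}$. Thus $\|\hat A(\nu)\|^2\lesssim B^CR^{-1/3}$, and \eqref{Ahat} follows.

\smallskip
\textbf{Step 4: the jumps in time.}
Let $\hat\Phi(\nu)$ be the Fourier transform of $\Phi$ in $(t,s)$. Apply \eqref{step} in each variable, using the compact support for $|\nu_j|\lesssim1$. For dyadic $L_1,L_2\ge1$ this gives
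\[
\int_{\langle\nu_1\rangle\sim L_1,\ \langle\nu_2\rangle\sim L_2}\|\hat\Phi(\nu)\|^2d\nu\lesssim(L_1L_2)^{-1}m(t_0).
\]
Split $\Phi=\Phi_{\rm lo}+\Phi_{\rm hi}$, where $\Phi_{\rm lo}$ corresponds to $|\nu_1|,|\nu_2|\le R^6$. Then
\[
\|\hat\Phi_{\rm lo}\|_{L^1_\nu}\lesssim(\log R)^2m(t_0)^{1/2},\quad
\|\Phi_{\rm hi}\|_{L^2_{t,s}}\lesssim R^{-3}m(t_0)^{1/2},\quad
\|\Phi\|_{L^2_{t,s}}\lesssim m(t_0)^{1/2}.
\]
The part of $\Xi$ with two low factors is at most $C\sup_\nu\|\hat A(\nu)\|\,\|\hat\Phi_{\rm lo}\|_{L^1}^2$. The rest is $O(R^{-1}m(t_0))$, because $\|A(t,s)\|\lesssim R^2$. With \eqref{Ahat}, this proves \eqref{Xi}.
\end{proof}

We can now prove the main bilinear estimate.

\begin{proposition}\label{bil}
Let $u_j=P_{N_j}u_j\in V_T$ for $j=1,2$. Let $K$ be the smallest and $N$ the largest of $N_0,N_1,N_2$. Then, uniformly in $T$,
\begin{equation}\label{bilest}
\|P_{N_0}\B(u_1,u_2)\|_V\lesssim\Gamma\log^5(4N/K)\,\|u_1\|_V\|u_2\|_V
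\end{equation}
with $\Gamma=N^{-1/2}$. If $N_0=K$, this holds with $\Gamma=KN^{-3/2}$.
\end{proposition}

\begin{proof}
By scaling we may take $N=1$. Set
\[
\Lambda_+=\iint u_1u_2\bar u_0,\qquad\Lambda_-=\iint\bar u_1\bar u_2\bar u_0.
\]
We show that, for step waves at frequencies $N_j$ with $[u_j]_2\le1$ and $[u_j]_\infty\le\mu_j\le1$,
\begin{equation}\label{two}
|\Lambda_\pm|\lesssim\Gamma\log^3B\qquad\text{and}\qquad|\Lambda_\pm|\lesssim B^C(\mu_1\mu_2)^{1/32}.
\end{equation}
This is enough. Indeed, by \eqref{dual} and Lemma \ref{atoms}, the constant in \eqref{bilest} is then at most
\[
C\sum_{n_1,n_2\ge0}\min\big(\Gamma\log^3B,\ B^C2^{-(n_1+n_2)/32}\big)\lesssim\Gamma\log^5B.
\]

Cut the three functions into frequency cubes of side $\kappa K$. The function of lowest frequency has $O(1)$ cubes. Each cube of one of the other two functions interacts with $O(1)$ cubes of the remaining one. By the Cauchy--Schwarz inequality, it suffices to prove the first bound in \eqref{two} for a single triple of cubes. The same is true for the second bound, since there are $O(B^3)$ triples.

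The resonance functions are
\[
\Omega_\pm=|\xi_1+\xi_2|^2\mp(|\xi_1|^2+|\xi_2|^2).
\]
Suppose first that $|\Omega_\pm|>3L$ on the triple, with $L\gtrsim K$. Suppose also that the product of any two of the three waves obeys $\|u_ju_l\|_{L^2}\lesssim P[u_j]_2[u_l]_2$. The term with $Q_L$ on all three factors vanishes. So $\Lambda_\pm$ is a sum of three terms, in which one factor carries $1-Q_L$ and the others carry $1$ or $Q_L$. By \eqref{mod},
\begin{equation}\label{nonres}
|\Lambda_\pm|\lesssim L^{-1/2}P.
\end{equation}
Interpolating \eqref{mod} with the $L^\infty$ bound gives $\|(1-Q_L)u_j\|_{L^{5/2}}\lesssim B\mu_j^{1/5}$. Placing the other two factors in $L^{10/3}$, we get $|\Lambda_\pm|\lesssim B(\mu_1\mu_2)^{1/5}$. Thus the second bound in \eqref{two} holds for such a triple.

\smallskip
\textbf{Case 1:} $\Lambda_-$, or $\Lambda_+$ with $N_0=K\le2^{-4}$.
Here $|\Omega_\pm|\gtrsim1$. If $K\le2^{-4}$, one cube is near the origin and the other two are nearly opposite, so they are at mutual distance $\gtrsim1$. Lemma \ref{Str} then gives $P=K$. If $K>2^{-4}$, the $L^4$ estimate gives $P=1\sim K$. By \eqref{nonres}, $|\Lambda_\pm|\lesssim K\le\Gamma$.

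In the remaining cases we consider $\Lambda_+$, and $\Gamma\sim1$. By symmetry we may assume that $N_1\sim1$ and $N_2\sim K$. Let $p,q$ be the centres of the cubes of $u_1,u_2$. Note that $\Omega_+=2\xi_1\cdot\xi_2$.

\smallskip
\textbf{Case 2:} $|p\cdot q|>\frac12|p||q|$.
Then $|\Omega_+|\gtrsim K$, and the $L^4$ estimate gives $P=K^{1/2}$. By \eqref{nonres}, $|\Lambda_+|\lesssim1$.

\smallskip
\textbf{Case 3:} $|p\cdot q|\le\frac12|p||q|$.
Apply the Cauchy--Schwarz inequality over the steps of $u_0$, and then Lemma \ref{key}. This gives
\[
|\Lambda_+|\lesssim\min\big(\log^{5/2}B,\ B^C\|u_1u_2\|_{L^2}^{1/16}\big).
\]
By Lemma \ref{Str}, $\|u_1u_2\|_{L^2}\lesssim(\mu_1\mu_2)^{1/2}$, and \eqref{two} follows.
\end{proof}

\section{Proof of Theorem \ref{Th1}}\label{sec5}
\subsection{Existence}
Let $s\ge-1/2$, and write $c^s_N(u)=N^s\|P_Nu\|_V$ and $c_N=c_N^{-1/2}$. The left side of \eqref{bilest} vanishes unless the two largest frequencies are comparable.

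If an input has the lowest frequency $K$, Proposition \ref{bil} leaves the factor $(K/N)^{1/2}\log^5(4N/K)$. If the output has it, the factor is $(K/N)^{s+1}\log^5(4N/K)$. Both are $O((K/N)^{1/4})$. Up to exchanging $u$ and $v$, we therefore have
\begin{align*}
c^s_{N_0}(\B(u,v))\lesssim{}&\sum_{K\lesssim N\sim N_0}\Big(\frac KN\Big)^{1/4}c_K(u)c^s_N(v)\\
&+\sum_{N\sim N'\gtrsim N_0}\Big(\frac{N_0}N\Big)^{1/4}c_N(u)c^s_{N'}(v).
\end{align*}
By Young's inequality,
\begin{equation}\label{X}
\|\B(u,v)\|_{X^s}\lesssim\|u\|_{X^{-1/2}}\|v\|_{X^s}+\|u\|_{X^s}\|v\|_{X^{-1/2}}.
\end{equation}
The same estimate holds on any time interval.

With $s=-1/2$, it follows that \eqref{Duh} is a contraction in a ball of $X^{-1/2}$ of radius $C\|\phi\|_{\dot H^{-1/2}}$. The Picard series converges, so the solution is analytic in $\phi$. If $\phi\in\dot H^s$, then \eqref{X} bounds the iterates in $X^s$, and so $u\in X^s$.

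For part (b), we claim that
\begin{equation}\label{Y}
\|\B(u,v)\|_{Y_1}\lesssim\|u\|_{Y_1}\|v\|_{Y_1}.
\end{equation}
Interactions with all frequencies $\ge1$ are estimated as above. Those with all frequencies $\lesssim1$ follow from the inequalities of H\"older and Bernstein.

Suppose next that an input has frequency $K<1$ and that the other two frequencies are $\sim N\gg1$. On $[0,1)$, Bernstein's inequality gives \eqref{bilest} with the constant $K^{3/2}$ as well. The sum over $K$ is therefore bounded by
\[
\sum_{K<1}\min\big(K^{3/2},\ N^{-1/2}\log^5(4N/K)\big)\lesssim N^{-1/2}\log^6N.
\]
If the output has frequency $K<1$, the sum over $K$ is $O(N^{-3/2}\log^5N)$, while the two inputs cost a factor $N$. Both contributions are summable in $N$, and \eqref{Y} follows.

Finally, for $u\in Y_T$ and small dyadic $\rho$,
\begin{equation}\label{scale}
\|u_\rho\|_{Y_1}^2\lesssim\rho\|P_{<1}u\|_{V_T}^2+\sum_{N\ge1}\min(\rho,N^{-1})\|P_Nu\|_{V_T}^2.
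\end{equation}
The right side tends to $0$ with $\rho$. We apply this to $u=U(t)\phi$, and solve the rescaled problem by contraction in $Y_1$. This gives (b) with $T=\rho^2$.

\subsection{Uniqueness}
In (b), two solutions in $Y_T$ become small after rescaling, by \eqref{scale}. By \eqref{Y} they agree on a short interval. This argument can be restarted at any time up to which they agree.

In (a), let $\tilde u\in X^{-1/2}$ be a solution that agrees with $u$ up to time $t_0$. The quadratic variation over $[t_0,t_0+\tau]$ of a continuous path of finite quadratic variation tends to $0$ with $\tau$ \cite[Proposition 5.8]{FV}. By dominated convergence in $N$, the norm of $\tilde u$ on this interval is $O(\delta)$ for small $\tau$. Then \eqref{X} gives $\tilde u=u$ there.

\subsection{Scattering}
Each path $U(-t)P_Nu(t)$ has finite quadratic variation on $\R^+$, so it converges in $L^2$ as $t\to\infty$. By dominated convergence in $N$, $U(-t)u(t)$ converges in $\dot H^s$ whenever $u\in X^s$. The bound on $\phi_+-\phi$ follows from \eqref{X}. \qed

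\section{Proof of Theorem \ref{Th2}}\label{sec6}
Replacing $u$ by $\bar\lambda_3u$, we may assume that $\lambda_3=1$. In this section $r$ and $R$ are real numbers $\ge1$. We measure the local mass by
\[
m_R(t)=\int|u(t,x)|^2e^{-|x|^2/8R^2}dx,\qquad y(R)=\frac1R\int_0^{R^2}m_R(t)\,dt.
\]
We test the equation against the Gaussians
\[
g_r(t,x)=U(-t)\,e^{-|x|^2/4r^2}=\frac{r^3}{(r^2-it)^{3/2}}\exp\Big(-\frac{|x|^2}{4(r^2-it)}\Big).
\]
With $w=w_r(t)=(r^2+t^2/r^2)^{1/2}$ we have $w^2\ge t$ and
\[
|g_r|=(r/w)^{3/2}e^{-|x|^2/4w^2}.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\Big|\int u(t)g_r(t)\,dx\Big|^2\lesssim r^3m_R(t)\qquad\text{if }w_r(t)^2\le2R^2.
\end{equation}
For $f\in\dot H^{-1/2}$, the same inequality on the Fourier side gives
\begin{equation}\label{LP}
\int_0^\infty\Big|\frac1r\int fg_r(0)\,dx\Big|^2\frac{dr}r
\lesssim\int_0^\infty\!\!\int|\hat f(\xi)|^2e^{-r^2|\xi|^2}d\xi\,dr\lesssim\|f\|_{\dot H^{-1/2}}^2.
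\end{equation}

The next lemma says that local mass always creates radiation at low frequency.

\begin{lemma}\label{pos}
Let $T_0\ge1$ and $u\in C([0,16T_0^2];L^2)$, with $y(R)\le C_0$ for $1\le R\le4T_0$. Let $F$ satisfy $|F-|u|^2|\le c_0|u|^2$, where $c_0$ is a small absolute constant. For $1\le r\le\sqrt{T_0}$, put
\[
b(r)=\frac1r\int_0^{T_0}\!\!\int Fg_r\,dx\,dt.
\]
Then, with constants depending only on $C_0$,
\begin{align}
\frac1r\int_t^{T_0}\!\!\int|u|^2|g_r|&\lesssim\Big(\frac r{w_r(t)}\Big)^{1/2}&&(0\le t\le T_0),\label{tail}\\
\int_{r_1}^{r_2}y(R)\frac{dR}R&\lesssim1+\int_{r_1}^{r_2}|b(r)|\frac{dr}r&&(1\le r_1\le r_2\le\sqrt{T_0}).\label{create}
\end{align}
\end{lemma}

\begin{proof}
We have $w\le2T_0$ for $t\le T_0$. For $W=2^jr\le2T_0$,
\begin{equation}\label{shell}
\int_{\{t\le T_0:\ W\le w<2W\}}\int|u|^2e^{-|x|^2/8w^2}\,dx\,dt\le2Wy(2W)\lesssim W.
\end{equation}
Multiplying by $r^{-1}(r/W)^{3/2}$ and summing over $W\gtrsim w_r(t)$ gives \eqref{tail}.

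To prove \eqref{create}, we write
\[
\int_{r_1}^{r_2}b(r)\frac{dr}r=\int_0^{T_0}\!\!\int F\,(H_{r_1}-H_{r_2})\,dx\,dt,
\]
where the change of variable $z=|x|/(2\sqrt{r^2-it})$ gives
\[
H_r=\int_r^\infty g_{r'}\frac{dr'}{r'^2}=\frac2{|x|}E\Big(\frac{|x|}{2\sqrt{r^2-it}}\Big),\qquad E(z)=\int_0^ze^{-\sigma^2}d\sigma.
\]

In the closed sector $|\arg z|\le\pi/4$, the function $E$ tends uniformly to $\sqrt\pi/2$ at infinity. On the two boundary rays,
\[
\re E(z)=\frac1{\sqrt2}\int_0^{|z|}(\cos\sigma^2+\sin\sigma^2)\,d\sigma>0\qquad(z\neq0),
\]
since both Fresnel integrals are positive. By the maximum principle, $\re E>0$ in the sector away from $0$. Since $E(z)=z+O(|z|^3)$, we get $\re E(z)\sim|E(z)|\sim\min(|z|,1)$ there. Hence
\[
\re H_r\sim|H_r|\sim(r+\sqrt t+|x|)^{-1}.
\]

Let $D=\{0\le t\le r_2^2,\ |x|\le r_2\}$. Since $\iint_D|u|^2\lesssim r_2$ and $c_0$ is small,
\begin{equation}\label{in}
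\re\iint_DF(H_{r_1}-H_{r_2})\ge c\iint_D\frac{|u|^2}{r_1+\sqrt t+|x|}-C.
\end{equation}

Outside $D$, either $|x|\ge r_2$ or $w\ge\sqrt t\ge r_2$. In both cases $e^{-|x|^2/8w^2}\lesssim(w/r_2)^{1/4}$. By \eqref{shell}, for $r\le r_2$,
\[
\frac1r\iint_{D^c,\ t\le T_0}|u|^2|g_r|\lesssim\sum_{W\ge r}\Big(\frac rW\Big)^{1/2}\Big(\frac W{r_2}\Big)^{1/4}\lesssim\Big(\frac r{r_2}\Big)^{1/4}.
\]
Integrating against $dr/r$, we see that $D^c$ contributes $O(1)$.

Finally, the left side of \eqref{create} is the integral of $|u|^2$ against the weight
\[
\int_{r_1}^{r_2}1_{t\le R^2}\,e^{-|x|^2/8R^2}\frac{dR}{R^2}.
\]
On $D$ this weight is $O((r_1+\sqrt t+|x|)^{-1})$. Outside $D$ it is $O(r_2^{-1}1_{t\le r_2^2}e^{-|x|^2/16r_2^2})$, which contributes $O(y(2r_2))=O(1)$. Together with \eqref{in}, this gives \eqref{create}.
\end{proof}

\subsection{Proof of part (a)}
The convolution of $\phi$ with $g_1(0)$ is not identically zero. After a translation we may therefore assume that $\int\phi\,g_1(0)\ne0$. Let $u$ be the solution with datum $\varepsilon\phi$, and let $F$ be the right side of \eqref{NLS}. Take any $T_0\ge1$ with $32T_0^2<T(\varepsilon\phi)$. The constants below depend on $\phi$, but not on $\varepsilon$ or $T_0$.

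\smallskip
\textbf{Step 1: upper bound for $y$.}
Let $\chi\ge0$ be smooth, equal to $1$ on $[0,1]\times\{|x|\le1\}$, and supported in $\{|t|<2,\ |x|<2\}$. For $R\le4T_0$, put $\theta=\chi(t/R^2,(x-x_0)/R)^4$. The equation gives
\begin{equation}\label{test}
\iint F\theta=-i\int u(0)\theta(0)+\iint u\,(-i\partial_t+\Delta)\theta.
\end{equation}
We have $\|\theta(0)\|_{\dot H^{1/2}}\lesssim R$ and $|(-i\partial_t+\Delta)\theta|\lesssim R^{-2}\theta^{1/2}$. Taking real parts,
\[
\iint|u|^2\theta\lesssim R+R^{1/2}\Big(\iint|u|^2\theta\Big)^{1/2},
\]
so $\iint|u|^2\theta\lesssim R$, uniformly in $x_0$. Summing over $x_0\in R\mathbb Z^3$ with Gaussian weights gives $y(R)\le C_0$ for $1\le R\le4T_0$. Thus Lemma \ref{pos} applies.

\smallskip
\textbf{Step 2: lower bound for $y$.}
Since $g_r$ solves the adjoint equation,
\begin{equation}\label{id}
\int u(t)g_r(t)\,dx=\varepsilon\int\phi\,g_r(0)\,dx-i\int_0^t\!\!\int Fg_r.
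\end{equation}
Take $r=1$. For $t\le\varepsilon^{-3}$ the local theory gives $\|u(t)\|_{L^2}\lesssim\varepsilon$, and $\|g_1(t)\|_{L^\infty}$ is integrable in time. So these times contribute $O(\varepsilon^2)$ to the last integral. By \eqref{tail}, later times contribute $O(\varepsilon^{3/2})$. Hence $|\int u(t)g_1(t)|\gtrsim\varepsilon$ for all $t\le T_0$. Using \eqref{CS} for $t\le R$, we get
\begin{equation}\label{seed}
y(R)\gtrsim\varepsilon^2\qquad(1\le R\le\sqrt{T_0}).
\end{equation}

Now let $1\le r\le R\le\sqrt{T_0}$ and $t=Rr$, so that $w_r(t)^2=r^2+R^2$. By \eqref{id}, \eqref{tail} and \eqref{CS},
\[
|b(r)|^2\lesssim r\,m_R(Rr)+\frac rR+\varepsilon^2\Big|\frac1r\int\phi\,g_r(0)\Big|^2.
\]
Put $S=\frac12\log T_0$ and
\[
Z(s)=\varepsilon^2+\int_1^{e^s}|b(r)|^2\frac{dr}r\qquad(0\le s\le S).
\]
We integrate the last inequality against $dr/r$. Since $\int_1^Rm_R(Rr)\,dr\le y(R)$, it follows from \eqref{LP} and \eqref{seed} that
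\begin{equation}\label{feed}
Z(s)\le C_1\big(y(R)+e^s/R\big)\qquad(e^s\le R\le e^S).
\end{equation}
In particular $Z\le C_1(C_0+1)$ on $[0,S]$.

\smallskip
\textbf{Step 3: iteration.}
Let $M\ge4C_1$ be a large constant. Fix $s$, put $\ell=M/Z(s)$, and suppose that $s+\ell\le S$. Then $e^{-\ell/2}\le2/\ell\le Z(s)/2C_1$. By \eqref{feed},
\[
y(R)\ge\frac{Z(s)}{2C_1}\qquad\text{for }s+\frac\ell2\le\log R\le s+\ell.
\]
Apply \eqref{create} with $r_1=e^s$ and $r_2=e^{s+\ell}$, and then the Cauchy--Schwarz inequality. This gives
\[
\frac M{4C_1}\le C_2\Big(1+M^{1/2}\Big(\frac{Z(s+\ell)-Z(s)}{Z(s)}\Big)^{1/2}\Big).
\]
If $M$ is large in terms of $C_1$ and $C_2$, we conclude that $Z(s+\ell)\ge2Z(s)$.

Let $s_0=0$ and $s_{n+1}=s_n+M/Z(s_n)$. As long as $s_n\le S$, we have $Z(s_n)\ge2^n\varepsilon^2$ and $s_{n+1}\le2M\varepsilon^{-2}$. If $S\ge2M\varepsilon^{-2}$, the process never stops and $Z$ is unbounded, which is impossible. So $\log T_0<4M\varepsilon^{-2}$ for every admissible $T_0$, and (a) follows. \qed

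\subsection{Proof of part (b)}
Let $u\in X^{-1/2}\cap C(\R^+;L^2)$ be a solution, and suppose that $\phi_+\ne0$. After a translation we may assume that $\int\phi_+g_1(0)\ne0$. By \eqref{X}, the function
\[
v=\I(|u|^2)=u-U(t)\phi-\B(u,u)
\]
is bounded in $\dot H^{-1/2}$. It solves $i\partial_tv+\Delta v=|u|^2$ with $v(0)=0$.

We have $\|(-i\partial_t+\Delta)\theta\|_{L^1_t\dot H^{1/2}}\lesssim R$. So \eqref{test}, written for $v$, gives $y(R)\lesssim1$ for all $R\ge1$. Hence Lemma \ref{pos} applies with $F=|u|^2$ and any $T_0$. In this case
\[
b(r)=\frac ir\int\big(U(-T_0)v(T_0)\big)\,g_r(0)\,dx,
\]
and \eqref{LP} gives $\int|b|^2dr/r\lesssim1$, uniformly in $T_0$. By \eqref{create},
\[
\int_1^{r_2}y(R)\frac{dR}R\lesssim1+(\log r_2)^{1/2}\qquad\text{for all }r_2\ge1.
\]
On the other hand, $\int u(t)g_1(t)\to\int\phi_+g_1(0)\ne0$. By \eqref{CS}, $y(R)\gtrsim1$ for large $R$. The left side above then grows like $\log r_2$, which is a contradiction. \qed

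\end{document}
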